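\documentclass[a4paper,twoside,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sp}{\operatorname{Sp}}

\title[Isoperiodic meromorphic forms in strata]{Isoperiodic meromorphic forms with zeros and poles of arbitrary orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
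We prove a transfer principle for the isoperiodic foliation of every stratum of meromorphic differentials of genus at least three with at least two zeros, for non-resonant residues and non-collinear periods. Outside a closed set of real codimension at least two, the closure of every leaf is a real analytic suborbifold described by Ratner's theory, and a period with dense modular orbit determines a single leaf in each connected component. It follows that generic isoperiodic sets are connected in each component, and that the foliation is ergodic.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Overview}

A stratum of abelian differentials is foliated by the families of forms whose integrals on closed cycles are constant. The leaves have positive dimension exactly when the forms have at least two distinct zeros. Transversally, the foliation is modelled on the action of an arithmetic group on the space of periods, and one would like the leaves to be as rigid as the orbits of this action. The obstacle is topological: forms with the same periods need not lie on the same leaf.

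When the zeros are allowed to be simple, this obstacle was removed by Calsamiglia, Deroin and Francaviglia \cite{CDF} for holomorphic forms, after work of McMullen \cite{McM}; see also \cite{Ham}. Their transfer principle was extended to two simple poles by Calsamiglia and Deroin \cite{CD}, and to more simple poles by Arzhakova, Calsamiglia and Deroin \cite{ACD}. For holomorphic forms with multiple zeros, ergodicity is due to Winsor \cite{W1} for connected strata and to Chaika and Weiss \cite{CW} in general. Recently, Winsor \cite{W2} classified the leaf closures in connected holomorphic strata outside a subvariety, using the theorem of Eskin, Mirzakhani and Mohammadi \cite{EMM}.

Much less is known for the other meromorphic strata, where that theorem is not available. Krichever, Lando and Skripchenko \cite{KLS} studied forms with real periods, simple zeros and one double pole. Faraco, Tahar and Zhang \cite{FTZ} described the leaves of the stratum $(1,1,-2)$ in genus one. In genus zero the leaves are algebraic, see \cite{CGPT}.

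Here we treat zeros and poles of \textit{any} orders, in every genus $g\geq 3$. The number of zeros can be as small as two, in which case the leaves are curves. All connected components are covered, including the hyperelliptic ones.

\subsection{Statement of results}

Let $\Sigma$ be a closed oriented surface of genus $g$ and $R\subset\Sigma$ a set of $n\geq 1$ points. Put $L=H_1(\Sigma\setminus R,\Z)$. The kernel of the intersection form is the peripheral module $\Pi\subset L$. For $E\subset R$, let $\pi_E$ be the sum of the peripheral classes around the points of $E$. The mapping class group acts on $L$ through the group
\[\Gamma\simeq \Sp(2g,\Z)\ltimes\Hom(\Z^{2g},\Pi)\]
of automorphisms that preserve the intersection form and fix $\Pi$ pointwise.

Fix a list $\mu$ of orders of zeros and of $n$ poles. Let $\Omega\mathcal S(\mu)$ be the manifold of forms of signature $\mu$, with labelled zeros and poles, marked by an identification of $L$ with the homology of the complement of the poles that respects intersections and peripheral classes. The stratum is $\Omega\mathcal S(\mu)/\Gamma$. Integration defines an equivariant submersion
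\[\Per:\Omega\mathcal S(\mu)\rightarrow\Hom(L,\C),\]
and the leaves are the connected components of its fibers.

The peripheral periods are constant on the leaves of the stratum. If $n=1$, so is the volume $\Re p\cdot\Im p$ of the period $p$. We fix these invariants.

\begin{definition}
A homomorphism $\alpha:\Pi\to\C$ is \textit{non-resonant} if $\alpha(\pi_E)\neq0$ whenever $\emptyset\neq E\subsetneq R$. Given such an $\alpha$, let $V$ be the set of $p\in\Hom(L,\C)$ that extend $\alpha$ and whose image is not contained in a real line. If $n=1$, we also prescribe the volume, which can be any real number.
\end{definition}

Let $\widetilde\cH$ be a connected component of $\Per^{-1}(V)$, and $\cH$ its image in the stratum. \textit{Throughout the paper $g\geq3$, there are at least two zeros, and $\alpha$ is non-resonant.}

\begin{theorem}[Transfer principle]\label{t:main}
There is a closed saturated set $Z\subset\cH$, locally contained in a semi-algebraic set of real codimension at least two in period coordinates, with the following properties.
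\begin{enumerate}
\item If $\Gamma p$ is dense in $V$, then exactly one connected component of $\Per^{-1}(p)\cap\widetilde\cH$ projects outside $Z$. Its projection is dense in $\cH$.
\item For every leaf $\mathcal L\subset\cH$, of period $p$, the set $\overline{\mathcal L}\setminus Z$ is a union of connected components of the real analytic suborbifold
\[\{\omega\in\cH\setminus Z:\ \Per(\omega)\in\overline{\Gamma p}\}.\]
\end{enumerate}
\end{theorem}

The orbit closures are listed in \cite{CD,ACD} for $n\geq2$, and in \cite{Kap,CDF} for $n=1$ and non-zero volume. In these cases $\Gamma p$ is dense if and only if $p(L)$ is dense in $\C$. If already $\alpha(\Pi)$ is dense in $\C$, the first item applies to every period.

\begin{theorem}[Connectedness]\label{t:connected}
For almost every $p\in V$, the set $\Per^{-1}(p)\cap\widetilde\cH$ is non-empty and connected. This holds as soon as $\Gamma p$ is dense and, whenever $e\in L\setminus\Pi$ and $k\in L$ have $\R$-linearly dependent periods, one has $k\in\Q e+\Q\ker\alpha$.
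\end{theorem}

\begin{corollary}\label{c:ergodic}
The isoperiodic foliation of $\cH$ is ergodic for the Lebesgue measure class. The stabilizer of $\widetilde\cH$ in $\Gamma$ contains a congruence subgroup.
\end{corollary}

An exceptional set is needed in general.

\begin{example}
Take a form of genus $h\geq2$ and signature $(2h,-2)$, with positive volume and dense periods. A cyclic triple cover branched at the zero, the pole and a third point has signature $(6h+2,2,-4)$, and its period has a dense orbit. Its leaf is obtained by moving the third point. So it is not dense, and it lies in $Z$.
\end{example}

We do not classify the leaves contained in $Z$, and we leave open the cases of genus at most two, resonant residues and collinear periods. For simple zeros and simple poles, the theorems of \cite{CD,ACD} are more precise than ours, since they need no set $Z$.

\section{Notations}

\begin{itemize}
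\item We divide the zeros once and for all into two non-empty groups, of total orders $m_1\leq m_2$. Put $M=m_1+m_2$ and $d=\gcd(m_1,m_2)$. Note that $M\geq 2g\geq6$.
\item $X\sim X'$: the marked forms $X,X'$ are on the same leaf.
\item $\gamma X$: the form $X$ marked so that a cycle of class $k$ now has class $\gamma k$. Its period is $\Per(X)\circ\gamma^{-1}$.
\item $\Gamma(N)$: the subgroup of $\Gamma$ acting trivially on $L/NL$.
\item $T_\lambda$: the transvection $k\mapsto k+(k\cdot\lambda)\lambda$.
\item A class is \textit{primitive} if it is so in $L/\Pi$, and \textit{simple} if it is non-zero and represented by a simple closed curve. A simple class in $\Pi$ is some $\pi_E$, so \textit{no simple class lies in} $\ker\alpha$.
\item A homomorphism to $\R$ is \textit{dense} on a subgroup if the image of this subgroup has rank at least two.
\item \textit{Bounded} means bounded in terms of $\mu$ only.
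\end{itemize}

\section{Strategy of the proof}

There is no induction on the genus. We work near forms with a single zero, and we deform them by splitting this zero into two. A path between forms with real periods persists when arbitrary imaginary parts are added. So most of the argument concerns real periods, for which forms are described by chord diagrams, as in \cite{ACD,KLS}.

{\bf Step 1. Small handles.} We study diagrams in which two crossing chords $a,b$ are very short. This handle can be turned around the rest of the diagram, and one of its chords can be reversed (Section \ref{s:handles}).

{\bf Step 2. Unipotent transformations.} Twisting many times about $a$ imitates an isoperiodic deformation of the rest of the diagram. By going forth, reversing the handle and coming back, we realize along a leaf a lattice in the unipotent radical of the stabilizer of $a$ (Section \ref{s:unipotent}). The idea of realizing unipotent subgroups along leaves is also central in \cite{W2}, with different subgroups.

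{\bf Step 3. Congruence subgroups.} An arithmetic argument then shows that, in a certain open set, two forms whose periods differ by an element of a congruence subgroup are on the same leaf (Section \ref{s:congruence}).

{\bf Step 4. Degeneration.} Outside a set of codimension two, every leaf meets such an open set (Section \ref{s:degeneration}).

In Section \ref{s:dynamics} we conclude with the theorems of Moore and Ratner, following \cite{Kap,McM,CDF}.

\section{Preliminary results and objects}

\subsection{Forms associated to ribbon graphs}\label{ss:graphs}

By a \textit{graph} we mean a connected oriented ribbon graph $\cG$, possibly with infinite legs, in which incoming and outgoing half-edges alternate around each vertex. Give each edge $e$ a length $\ell(e)\in\C$ with $\Re\ell(e)>0$. Replace $e$ by a vertical strip, with a marked point on each side, the two points differing by $\ell(e)$. Replace each leg by a half-plane, and glue the vertical half-lines according to the ribbon structure. This gives a meromorphic form $X(\cG,\ell)$. A vertex of valence $2m+2$ is a zero of order $m$, or a marked point if $m=0$. The edges are saddle connections, and $\cG$ is a deformation retract of the complement of the poles.

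Conversely, a form with zeros and poles and with no vertical saddle connection is of this kind in a unique way, and $\ell$ is a system of period coordinates \cite{BS,HKK}. Any saddle connection is, up to sign, the sum of the edges whose strips it crosses. We have $e^{i\theta}X(\cG,\ell)=X(\cG,e^{i\theta}\ell)$ as long as the lengths stay in the right half-plane during the rotation.

If $\ell$ is real, $\cG$ is the union of the horizontal separatrices. We obtain in this way all the forms with real periods whose zeros have the same height $\Im\int\omega$.

We also use forms in which some of the labelled zeros have merged. Their local isoperiodic deformations are given by Schiffer variations; see \cite{KZ,ACD}. At a cluster of zeros of orders $\nu_i$, they are parametrized by the polynomials with derivative $\prod(z-z_i)^{\nu_i}$. The condition that the $z_i$ are distinct removes a proper analytic subset, which does not disconnect. So a form with merged zeros determines a unique leaf of $\Omega\mathcal S(\mu)$, which is constant under isoperiodic deformation. We regard the form as lying on this leaf.

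Adding a coboundary to $\ell$ is an isoperiodic deformation. If one edge between distinct vertices shrinks to a point, the limit is the form associated to the contracted graph.

\begin{lemma}\label{l:lift}
Suppose $X(\cG,\ell)\sim X(\cG',\ell')$ with $\ell,\ell'$ real. If $u,u'$ are real functions on the edges that induce the same homomorphism on $L$, then $X(\cG,\ell+iu)\sim X(\cG',\ell'+iu')$.
\end{lemma}

\begin{proof}
Splitting the vertices slightly, we can assume that no zeros are merged. A compact path in a leaf persists in the nearby leaves, and the isoperiodic subsets of each chart are convex. So the conclusion holds for $(tu,tu')$ with $t>0$ small. Now apply the matrix $\operatorname{diag}(1,1/t)$.
\end{proof}

\subsection{Chord diagrams and moves}

A \textit{diagram} is a graph with one vertex. We view its half-edges as points on a circle, and call its edges \textit{chords}. They form a basis of homology, and we use the same letter for a chord and its class. A chord $e$ has an outgoing end $e^+$ and an incoming end $e^-$. The two arcs between them are its \textit{sides}. Each contains an even number of half-edges, its \textit{size}. Two chords have intersection $\pm1$ if they cross and $0$ otherwise.

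A \textit{splitting} of orders $(m,m')$ divides the circle into arcs of sizes $2m+1$ and $2m'+1$. These become two vertices joined by a new edge, whose orientation is imposed by alternation. Suppose that the lengths are real, and let the new edge grow isoperiodically. The edges joining the two vertices in the same direction grow, and those in the opposite direction shrink. If a single edge $e$ vanishes first, we contract it and get a new diagram. This is a \textit{move} with \textit{pivot} $e$. The new edge becomes a chord of class $e$, so we keep that name for it. The inverse of a move is a move with the same pivot.

Explicitly, a move changes the circle by
\begin{equation}\label{eq:move}
e^+\,B\,C\,e^-\,C'\,B'\ \longmapsto\ e^+\,C\,B\,e^-\,B'\,C',
\end{equation}
where $B'e^+B$ is one arc of the splitting. The blocks $B,B'$ have sizes $2j,2j'$ with $j+j'\in\{m,m'\}$, and we denote the move by $[j,j']$. Any other chord $h$ becomes
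\begin{equation}\label{eq:classes}
h+\big(\mathbf 1_{B\cup B'}(h^-)-\mathbf 1_{B\cup B'}(h^+)\big)\,e .
\end{equation}
Any such blocks can be used, provided that the new lengths are positive. For $m=1$ and one empty block, this is the move used in \cite{ACD}.

Moves on diagrams of genus $g$ will always have orders $(m_1,m_2)$, so they preserve the leaf.

\begin{lemma}[Twist]\label{l:twist}
For every chord $e$ and either sign, there is a sequence of moves with pivot $e$ that returns to the same diagram and acts on the chords by $T_e^{\pm m_1}$. If the sides of $e$ have sizes $2m_1$ and $2m_2$, the same holds for $T_e^{\pm1}$, with a single move.
\end{lemma}

\begin{proof}
One side has size $2w\geq2m_1$. Apply $w$ times the move $[m_1,0]$ or $[0,m_1]$ whose block lies in this side. The side is permuted cyclically, and each of its half-edges is in the block $m_1$ times. Conclude by \eqref{eq:classes}, and invert the sequence for the other sign. If $w=m_1$, one move suffices.
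\end{proof}

In the second case of the lemma we call $e$ \textit{cylindrical}.

\section{Forms with a single zero and a small handle}\label{s:handles}

\subsection{Handles and their types}

A \textit{handle} is a pair $(e,f)$ of crossing chords. Cutting along $e$ gives a graph whose two vertices are the sides of $e$. Contracting $f$ in this graph gives a diagram $Y$ of genus $g-1$, the \textit{base} of the handle. Up to exchanging $e$ and $f$, the two circles read
\begin{equation}\label{eq:base}
e^+A_1\,f^+A_2\,e^-A_3\,f^-A_4\qquad\text{and}\qquad A_1A_4A_3A_2 .
\end{equation}
In particular the construction is symmetric in $e,f$. The homology of $Y$ is $e^\perp/\Z e\simeq L_0$, where $L_0=\langle e,f\rangle^\perp$, and its chords are the projections to $L_0$ of the other chords.

A \textit{type} is a way of inserting a handle in $Y$, that is, of cutting the circle of $Y$ into four arcs as in \eqref{eq:base}. There are finitely many types. Let $\rho$ be the operation on types that advances the four cuts by two half-edges.

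A move with pivot $e$ permutes each side of $e$ cyclically. Hence moves with pivot $e$ or $f$ preserve $Y$ and its classes in $L_0$. A sequence of such moves is \textit{free} if it can be performed whenever $e$ and $f$ are short enough compared with the chords of $Y$, \textit{whatever the ratio of their lengths}. The twist about $e$ that lengthens $f$ is free, since each of its moves adds $0$ or $e$ to $f$. The same holds with $e,f$ exchanged. By inserting such a twist before each move, we can make any sequence free without changing its effect on types.

\begin{lemma}[Rotation]\label{l:rotation}
For each type $\tau$, there is a free sequence from $\tau$ to $\rho\tau$ that preserves the classes $e$ and $f$.
\end{lemma}

\begin{proof}
Let $2w,2w'$ be the sizes of the sides of $e$, so $w+w'=M$. The moves $[j,m_1-j]$ are indexed by $\max(0,m_1-w')\leq j\leq\min(w,m_1)$, and there are at least two of them. The move of index $j+1$ followed by the inverse of the move of index $j$ carries the first two half-edges of each side of $e$ to the end of this side. Call this operation $R_e$.

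Say that $e$ is \textit{loose} if none of these four half-edges belongs to $f$. In that case the two moves add the same multiple of $e$ to $f$. For the smallest index, $B$ is empty or $B'$ is a whole side. For the largest index, $B'$ is empty or $B$ is a whole side. By \eqref{eq:classes}, the multiple is non-negative in at least one of these two cases. So $R_e$ can be performed by a free sequence, and it preserves $e$ and $f$. Afterwards $f$ is loose. In \eqref{eq:base}, $R_e$ advances two opposite cuts by two half-edges, and $R_f$ advances the other two. This proves the lemma when one of the two chords is loose.

Every type can be changed into one with a loose chord. Indeed, if a side of $e$ has size two, iterating $R_e$ gives all possible sizes to the sides of $f$. So, exchanging $e$ and $f$ if necessary, we can assume $w,w'\geq2$. Among the iterates of $R_e$, the proportion for which $e$ is not loose is then at most $1/w+1/w'<1$.

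Finally, take a free sequence from $\tau$ to a type $\tau'$ with a loose chord. The same sequence takes $\rho\tau$ to $\rho\tau'$, with the same change of classes. Follow it from $\tau$ to $\tau'$, pass to $\rho\tau'$, and follow it backwards.
\end{proof}

On a base, splittings and moves will always have orders $(m_1-1,m_2-1)$.

\begin{lemma}[Steering]\label{l:steering}
Up to exchanging $e$ and $f$, any handle can be changed by a free sequence into one for which $e$ is cylindrical. Moreover, if $e$ is cylindrical and a splitting of $Y$ is given, there is a free sequence preserving the classes $e,f$ after which cutting along $e$ gives this splitting, with $f$ as the new edge.
\end{lemma}

\begin{proof}
Let $w(e)$ be half the size of the side of $e$ containing $f^+$, and define $w(f)$ similarly. Each move of a twist about $e$ changes $w(f)$ modulo $d$ by $0$ or by $\pm w(e)$, with a fixed sign. The second case occurs whenever the end of $f$ is in the block. So we can add any multiple of $w(e)$ to $w(f)$ modulo $d$, and conversely. By Euclid's algorithm we can assume that $d$ divides $w(e)$.

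If $w(e)>m_1$, there is a move with pivot $f$ for which an arc of size $2m_1+1$ around $f^+$ lies inside a side of $e$. It leaves the class $e$ unchanged, so it is free, and it decreases $w(e)$ by $m_1$. If $w(e)<m_1$, an arc of size $2m_2+1$ around $f^-$ gives in the same way a move that increases $w(e)$ by $m_2$. In both cases we subtract $m_1$ modulo $M$. Since $\gcd(m_1,M)=d$, we eventually reach $w(e)=m_1$. Likewise we can reach $w(e)=m_2$.

Thus we can prescribe the order of the vertex from which $f$ starts. The powers of $\rho$ act transitively on the splittings with this property, so Lemma \ref{l:rotation} concludes.
\end{proof}

\subsection{Reversing a handle}

\begin{lemma}[Reversal]\label{l:reversal}
Consider a diagram with real lengths and a sufficiently small handle $(e,f)$, with $e$ cylindrical and $\ell(f)\leq\ell(e)$. Its leaf contains a diagram with real lengths and a handle $(e,2e-f)$ over the same base. The chord $e$ is still cylindrical, and the new type depends only on the old one.
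\end{lemma}

\begin{proof}
Use the splitting in which $B$ is a whole side of $e$ and $B'$ is empty, and give the new edge $r$ a very small length. The edges $e$ and $r$ are consecutive at both vertices. They bound a lower corner at the vertex of $e^+$ and an upper corner at the other. Raise the first vertex slightly. These two corners open into a horizontal cylinder, whose circumference $l$ is the original length of $e$. The only short saddle connections between the two zeros are $f$ and those crossing this cylinder.

Move one zero horizontally by $2l$, in the direction that shortens $f$. Nothing degenerates, because the zeros have different heights. The cylinder undergoes two full twists, and the real part of $f$ becomes negative. Now bring the zeros back to the same height, and contract the twisted copy of $r$.

We obtain a diagram with two short chords. One is the core of the cylinder, of class $e$. Its sides come from the two zeros, so it is cylindrical. The other is $f$ reversed, and has class $2e-f$. The deformation takes place within distance $O(l)$ of the handle, so the base is unchanged. The result depends continuously on the lengths, hence its type is constant.
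\end{proof}

\section{Unipotent transformations along the leaves}\label{s:unipotent}

Fix a base $Y$ and a type $\tau$ with $e$ cylindrical and $e\cdot f=1$. Fix a marking, and write $L=\Z a\oplus\Z b\oplus L_0$, where $a,b$ are the classes of $e,f$. Let $X(\tau,x)$ be the form whose chords have the lengths given by $x\in\Hom(L,\C)$. For an open set $O\subset\Hom(L_0,\R)$, relatively compact in the cone of positive lengths on $Y$, and for small $\varepsilon$, put
\[\cA(\varepsilon,O)=\{x\in\Hom(L,\R):\ x(a),x(b)\in(0,\varepsilon),\ x_{|L_0}\in O\}.\]

\begin{definition}
An element $\gamma\in\Gamma$ is \textit{realized at} $x$ if $X(\tau,x)\sim\gamma X(\tau,x\circ\gamma)$. It is \textit{realized on} a set if it is realized at $x$ whenever $x$ and $x\circ\gamma$ belong to this set.
\end{definition}

If $\gamma$ is realized at $x$ and $\gamma'$ at $x\circ\gamma$, then $\gamma\gamma'$ is realized at $x$.

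For $\xi\in a^\perp$, let $u(\xi)\in\Gamma$ be defined by
\[a\mapsto a,\qquad b\mapsto b+\xi,\qquad k\mapsto k-(k\cdot\xi)a\quad(k\in L_0).\]
These elements form a group, and $u(\xi)u(\xi')\in u(\xi+\xi'+\Z a)$. Replacing $x$ by $x\circ u(\xi)$ translates $x_{|L_0}$ by $x(a)\,\xi^*$, where $\xi^*(k)=\xi\cdot k$.

Given positive lengths $y$ on $Y$, let $W(y)\subset L_0$ be the subgroup generated by the pivots of all the finite sequences of moves that can be performed from $(Y,y)$. Finitely many sequences suffice, so $W(y')\supset W(y)$ for $y'$ near $y$.

\begin{proposition}\label{p:unipotent}
There are a ball $O\ni y$, a number $\varepsilon>0$ and a subgroup $\Lambda$ of finite index in $W(y)$ such that $u(\xi)$ is realized on $\cA(\varepsilon,O)$ for all $\xi\in\Lambda+\Z a$.
\end{proposition}

\begin{proof}
The elements $u(ja)$ are realized by Lemma \ref{l:twist}. We use them without mention to keep the second chord of the handle shorter than $a$.

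We first imitate a move $Y\to Y'$ with pivot $\lambda$, starting from a small handle $(a,f)$ over $Y$ with $a$ cylindrical. By Lemma \ref{l:steering}, we can assume that cutting along $a$ gives the splitting of this move. Twist about $a$ so as to lengthen $f$. In the cut graph, each twist makes the new edge grow isoperiodically by $x(a)$. Stop when the pivot, which is a chord $h$ of our diagram, has length at most $x(a)$. The other chords are still long, so $(a,h)$ is a small handle over $Y'$. Since $f$ and $h$ join the two vertices in opposite directions, $h\equiv\lambda-f$ modulo $a$.

We can apply Lemma \ref{l:reversal} either before or after this operation. So we can pass from $Y$ to $Y'$ and change $f$, modulo $a$, into \textit{either} $f+\lambda$ \textit{or} $f-\lambda$.

Now let $\lambda$ be the last pivot of a sequence of moves from $(Y,y)$. Imitate this sequence, and then its inverse. Choose the signs so that the two contributions of the last move add up, and all the others cancel. We return to $Y$, with $b$ changed into $b+2\lambda$ modulo $a$. The classes of the handle and of the base have therefore been changed by an element of $u(2\lambda+\Z a)$. This works for all sufficiently small handles and all base lengths near $y$.

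The type has been changed by a map $\phi$, independent of the lengths, of the finite set of types with $e$ cylindrical and $e\cdot f=1$. Choose $i\geq0$ and $q>0$ with $\phi^{i+q}\tau=\phi^i\tau$. Perform the construction $i+q$ times. Then undo it $i$ times, along the sequence of types $\phi^i\tau,\ldots,\tau$. This realizes $u(2q\lambda)$, up to a power of $u(a)$.

Finitely many such classes $2q\lambda$ generate a subgroup $\Lambda$ of finite index in $W(y)$. Let $O$ be a ball around $y$ whose closure lies in the region where all these constructions work. Any $\xi\in\Lambda$ is a sum of generators and their opposites whose partial sums stay at a uniformly bounded distance from the segment $[0,\xi]$. If $x$ and $x\circ u(\xi+ja)$ lie in $\cA(\varepsilon,O)$, the successive base lengths stay within $O(\varepsilon)$ of a segment in $O$. So every step can be performed if $\varepsilon$ is small.
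\end{proof}

\begin{lemma}\label{l:span}
Suppose that $y(k)\neq0$ for every simple class $k\in L_0$ with bounded coordinates in the chords of $Y$, and for every $k$ with $k\cdot W(y)\neq0$. Then $W(y)=L_0$.
\end{lemma}

\begin{proof}
Let $h$ be a chord of $Y$. Choose a splitting that separates its two ends, with new edge $r$, and move one vertex relative to the other by $t+i$, with $t\in\R$. The saddle connections from the lower vertex to the upper one cross finitely many horizontal strips and cylinders, which are sheared as $t$ varies. Each such saddle connection $s$ is vertical at exactly one time $t_s$, and these times are locally finite. Orienting $r$ and $h$ upwards, we have $t_r=0$, and $h-r$ is the class of the chord $h$ up to sign.

Bring the two vertices back to the same height at time $t$. If $t$ is none of the $t_s$, we get a graph with two vertices, which is constant between consecutive times. If $t=t_s$ for a single $s$, we get a diagram, which is the contraction of $s$ in the two adjacent graphs. Two consecutive single times $t_s,t_{s'}$ therefore give a move with pivot $\pm(s'-s)$. If all the times from $0$ to $t_h$ are single, it follows that $h\in W(y)$.

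Otherwise, let $t_*=t_s=t_{s'}$ be the first multiple time, and put $k=s-s'$. Then $y(k)=0$. The class $k$ is non-zero: if not, $s\cup s'$ would bound a subsurface without poles, which would have area zero by Stokes' formula, as $\Im\omega$ is exact and the boundary is vertical. So $k$ is simple.

Suppose that $s$ crosses a cylinder with core $c$ and circumference less than $|t_*|/2$. For a suitable orientation of $c$, the times of $s-c$ and $s-2c$ lie strictly between $0$ and $t_*$. Hence $c\in W(y)$. If $s'$ crossed the same cylinder, then $s-c$ and $s'-c$ would give an earlier multiple time. So $k\cdot c=\pm1$, contrary to the second hypothesis. The same applies to $s'$.

Thus, at time $0$, each of $s,s'$ crosses a strip or turns at most twice around a cylinder. As the height tends to zero, each strip or cylinder collapses to a path in $Y$ that runs through every chord at most once. So $k$ has bounded coordinates, contrary to the first hypothesis.
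\end{proof}

\section{Realization of a congruence subgroup}\label{s:congruence}

We keep the notations of Section \ref{s:unipotent}. Let $\Gamma_0\subset\Gamma$ be the subgroup fixing $a$ and $b$. It is the analogue of $\Gamma$ for $L_0$.

\begin{proposition}\label{p:congruence}
Suppose $W(y)=L_0$. There are a convex neighborhood $O'$ of $y$, a number $\varepsilon'>0$ and an integer $N$ with the following property. Let
\[U=\{x\in\cA(\varepsilon',O'):\ x(a)<x(b)\}.\]
If $x\in U$ is dense, $\gamma\in\Gamma(N)$ and $x\circ\gamma\in U$, then $\gamma$ is realized at $x$.
\end{proposition}

\subsection{Two arithmetic lemmas}

A \textit{slice} is the affine space of real periods with a given restriction to $\Pi$. The classes that take both signs on a given ball of a slice are the integral points of a non-empty symmetric open cone. If $\lambda_0$ is in this cone and $\lambda\cdot\lambda_0\neq0$, then $T_{\lambda_0}^j\lambda$ is in the cone for all large $j$.

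\begin{lemma}\label{l:dense}
In genus at least two, the $\Gamma(N)$-orbit of a dense real period $x$ is dense in its slice.
\end{lemma}

\begin{proof}
Fix a ball in the slice. The group $\Gamma(N)$ has finitely many orbits of primitive classes. By the preceding remark, each has a representative vanishing at some point of the ball.

We can write $L=\Z k\oplus L'$ with $\Pi\subset L'$ and $x$ dense on $L'$. So $x$ takes arbitrarily small non-zero values on the primitive classes of $k+L'$. After acting by $\Gamma(N)$, we can therefore assume that $x(a)$ is non-zero and as small as we wish, where $a$ is one of our representatives. Complete it to a decomposition $\Z a\oplus\Z b\oplus L_0$. The elements $u(N\xi)$, $\xi\in L_0$, followed by the elements $u(Nja)$, move $x_{|L_0}$ and then $x(b)$ along lattices of mesh $O(|x(a)|)$. So they bring $x$ into the ball.
\end{proof}

\begin{lemma}\label{l:chain}
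Let $N\geq2$, let $O\subset\Hom(L_0,\R)\setminus0$ be open, and put
\[U=\{x:\ 0<x(a)<x(b)<\varepsilon,\ x_{|L_0}\in O\}.\]
Suppose that $x\in U$ is dense, $\gamma\in\Gamma(N^2)$ and $x\circ\gamma\in U$. Then there are $1=\delta_0,\ldots,\delta_r=\gamma$ in $\Gamma(N)$ such that $x\circ\delta_i\in U$ and each $\delta_i^{-1}\delta_{i+1}$ fixes $a$ or $b$.
\end{lemma}

\begin{proof}
By a \textit{pair} we mean an element $(a',b')$ of the $\Gamma(N)$-orbit of $(a,b)$. Then $(a',b'+N\xi)$ is a pair for all $\xi\in a'^\perp$, and symmetrically. A pair is \textit{admissible} if $0<x(a')<x(b')<\varepsilon$ and $x$ is dense on $\langle a',b'\rangle^\perp$. By Lemma \ref{l:dense} for $\Gamma_0$, an admissible pair can be written $(\delta a,\delta b)$ with $\delta\in\Gamma(N)$ and $x\circ\delta\in U$. So it suffices to join $(a,b)$ to $(\gamma a,\gamma b)$ through admissible pairs, changing one vector at a time. We use three observations.

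(i) \textit{If $x$ is dense on a subgroup $F$, then the elements of a coset of $F$ on which $x$ lies in a given open interval are not contained in finitely many proper affine subspaces of this coset.} Indeed, $F\otimes\Q$ has bases in $F$ on which $x$ is arbitrarily small, so these elements contain arbitrarily large grids.

(ii) \textit{If $x$ is dense on $F$, it is dense on the kernel of every form in $\Hom(F,\Q)$ outside a fixed plane.} Take the plane spanned by two independent forms $\varphi_1x,\varphi_2x$, where $\varphi_1,\varphi_2:\R\to\Q$ are $\Q$-linear.

(iii) \textit{If $x(a')\neq0$ and $x$ is dense on $a'^\perp$, then $x$ is dense on $\langle a',b'+N\xi\rangle^\perp$, unless $\xi$ lies in a fixed affine line modulo $\Z a'+\Pi$. The same holds with $a',b'$ exchanged.} Indeed, this restriction has the same image as $x+Nx(a')\xi^*$ on $\langle a',b'\rangle^\perp$. Choose $\varphi_1,\varphi_2$ with values $1,0$ at $x(a')$, and with $\varphi_2x\neq0$ on $\langle a',b'\rangle^\perp$. If the image has rank at most one, then $\varphi_1x+N\xi^*\in\Q\,\varphi_2x$.

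As $x$ is dense and $x_{|L_0}\neq0$, it is dense on $a^\perp$ or on $b^\perp$. By (i) and (iii), we can make $(a,b)$ admissible by adding an element of $N^2L$ to one of its vectors. Do the same with $(\gamma a,\gamma b)$. We get admissible pairs $(a_1,b_1)$ and $(a_2,b_2)$ that are congruent modulo $N^2$. Put $L_2=\langle a_2,b_2\rangle^\perp$.

In $L_2/\Pi$, take a complement to a rank one direct summand containing the projection of $a_1$. It has rank $2g-3\geq3$, and its primitive vectors are primitive modulo $a_1$. By (ii), one of them lifts to $z\in L_2$ such that $x$ is dense on $\langle a_1,z\rangle^\perp$. We have $z\cdot a_1^\perp=\Z$, and $N$ divides $z\cdot b_1$. Hence the $\xi\in a_1^\perp$ for which
\[b_3=b_1+N\xi\quad\text{satisfies}\quad z\cdot b_3=N\]
form a coset of $\langle a_1,z\rangle^\perp$. This coset has dimension at least $2g-3$ modulo $\Z a_1+\Pi$. Its image in $\Hom(L_2,\Q)$ also has dimension at least $2g-3$, because $a_1^\perp\cap\langle a_2,b_2\rangle$ has rank one. By (i)--(iii), we can choose $\xi$ so that $(a_1,b_3)$ is admissible and $x$ is dense on $L_2\cap b_3^\perp$.

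Now $L_2\cdot b_3=N\Z$ and $a_2\cdot b_3\equiv1$ modulo $N^2$. Hence the $\lambda\in L_2$ for which
\[a_3=a_2+N\lambda\quad\text{satisfies}\quad a_3\cdot b_3=1\]
form a coset of $L_2\cap b_3^\perp$. For such $\lambda$ we have $a_3\in a_1+Nb_3^\perp$. The coset has dimension at least $2g-4\geq2$ modulo $\Z b_2+\Pi$, and also modulo $\Z b_3+\Pi$. By (i) and (iii), we can choose $\lambda$ so that $(a_3,b_2)$ and $(a_3,b_3)$ are admissible. The required chain is
\[(a_1,b_1),\ (a_1,b_3),\ (a_3,b_3),\ (a_3,b_2),\ (a_2,b_2).\qedhere\]
\end{proof}

\subsection{Proof of Proposition \ref{p:congruence}}

By Proposition \ref{p:unipotent}, for some $N_0$ the group $K=u(N_0L_0+\Z a)$ is realized on some $\cA(\varepsilon,O)$. Put $c=m_1$ and $\beta=T_b^c$, so that $\beta a=a+cb$. Since the twist is free, $\beta$ is realized on this set too if $\varepsilon$ is small.

\textit{Part 1: generators for $\Gamma_0$.} We use the following theorem \cite{Tits,BMS}: for $h\geq2$ and $q\geq1$, the $q$-th powers of the root elements of $\Sp(2h,\Z)$ generate a group containing a congruence subgroup. Let $k_i$ lift a symplectic basis of $L_0/\Pi$, and let $\pi_j$ be a basis of $\Pi$. If $k\cdot k'=0$, then $T_{k+k'}T_k^{-1}T_{k'}^{-1}$ is the map $z\mapsto z+(z\cdot k)k'+(z\cdot k')k$. So, if $\mathcal C$ is the finite set of classes $k_i$, $k_i+k_j$, $k_i+\pi_j$, the elements $T_\lambda^q$ with $\lambda\in\mathcal C$ generate a group containing some $\Gamma_0(N_1)$. We take $q=2cN_0^2$, and $N_1$ divisible by $N_0$.

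Let $O'$ be a convex neighborhood of $y$, relatively compact in $O$. Replacing $\mathcal C$ by its image under a large power of a suitable transvection, we can assume that each $\lambda\in\mathcal C$ takes both signs on the slice of $O'$ through $y$. By keeping only the nearby slices, we can assume this for every slice of $O'$.

\textit{Part 2: the stabilizer of $a$.} Choose $0<\varepsilon_2\ll\varepsilon_1\ll\varepsilon$. We claim that every $\gamma\in\Gamma(N_1)$ fixing $a$ is realized on $\cA(\varepsilon_2,O')$.

Let $\lambda\in\mathcal C$, and let $x\in\cA(\varepsilon,O)$ satisfy $x(a)<\varepsilon_2$ and have peripheral periods occurring in $O'$. Using $K$, we can bring $x_{|L_0}$ within $O(\varepsilon_2)$ of a point of $O'$ where $\lambda$ vanishes, and arrange $\varepsilon_1<x(b)<2\varepsilon_1$. Put
\[v=u(\pm N_0\lambda),\qquad v'=\beta\,u(\pm N_0\lambda)\,\beta^{-1}.\]
A direct computation gives
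\[v'a=a\mp cN_0\lambda,\qquad vv'v^{-1}v'^{-1}=T_\lambda^{\pm q}.\]
Choose the sign in $v'$ so that $x(v'a)\geq x(a)$. The sign in $v$ then gives either exponent. When the four factors are applied in turn, $x(a)$ stays positive and $O(\varepsilon_2)$, the value $x(b)$ changes by $O(\varepsilon_2)$, and $x_{|L_0}$ changes by $O(\varepsilon_1)$. So all the intermediate periods, and their compositions with $\beta$, lie in $\cA(\varepsilon,O)$. Hence $T_\lambda^{\pm q}$ is realized at this point.

Write $\gamma=u\,t_1\cdots t_r$, with $u\in K$ and each $t_i$ of the form $T_\lambda^{\pm q}$. By the above, some $\delta=u_1t_1\cdots u_rt_r$ with $u_i\in K$ is realized at $x$, and $x\circ\delta\in\cA(\varepsilon,O)$. As $\Gamma_0$ normalizes $K$, we have $\delta^{-1}\gamma\in K$. This element is realized at $x\circ\delta$, which proves the claim.

\textit{Part 3: conclusion.} Put $b^*=\beta a/c=b+a/c$ and $L^*=\Z a\oplus\Z b^*\oplus L_0$, and let $\Gamma^*$ be the corresponding group. We have $cL\subset L^*$ and $cL^*\subset L$. So, with $N_2=2c^2N_1$ and $N=c^2N_2^2$,
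\[\Gamma(N)\subset\Gamma^*(N_2^2),\qquad\Gamma^*(N_2)\subset\Gamma(N_1).\]
Let $U^*=\{x:\ 0<x(a)<x(b^*)<\varepsilon_2/c,\ x_{|L_0}\in O'\}$. If $x\in U^*$, both $x$ and $x\circ\beta$ lie in $\cA(\varepsilon_2,O')$. By Part 2 and conjugation by $\beta$, every element of $\Gamma^*(N_2)$ fixing $a$ or $b^*$ is realized on $U^*$. Apply Lemma \ref{l:chain} to $L^*$, and take $\varepsilon'$ so small that $U\subset U^*$.\qed

\section{Isoperiodic degeneration to a small handle}\label{s:degeneration}

\begin{definition}\label{d:chart}
Let $\tau,U,N$ be as in Proposition \ref{p:congruence}, for any base and any marking, and let $\theta\in\R$. The associated \textit{standard section} is
\[\sigma(p)=e^{i\theta}X(\tau,e^{-i\theta}p),\quad\text{defined on}\quad V_\sigma=\{p\in V:\Re(e^{-i\theta}p)\in U\}.\]
We let $Z\subset\cH$ be the union of the leaves that meet no standard section.
\end{definition}

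The leaves meeting a section form an open set, so $Z$ is closed.

\begin{lemma}\label{l:degeneration}
Let $X\in\cH$ be on the leaf of a form with a single zero and period $p$. Put $x_\theta=\Re(e^{-i\theta}p)$. Suppose that this form equals $e^{i\theta}X(\mathcal D,e^{-i\theta}p)$, for a fixed diagram $\mathcal D$ and all $\theta$ in an open interval with endpoint $\theta_0$. Suppose that $x_{\theta_0}$ vanishes on a chord $e\notin\Pi$, and that
\begin{equation}\label{eq:generic}
x_{\theta_0}(k)=0\ \Longrightarrow\ k\in\Q e+\Q\ker\alpha
\end{equation}
for the classes $k$ with bounded coordinates in the chords of $\mathcal D$. Then $X\notin Z$.
\end{lemma}

\begin{proof}
Since $e\notin\Pi$, some chord crosses it. Among the chords crossing it with a given sign, let $f$ minimize $x_{\theta_0}$. Let $Y$ be the base of $(e,f)$, and $y_0$ the restriction of $x_{\theta_0}$ to $L_0$. By the choice of $f$, the values of $y_0$ on the chords of $Y$ are non-negative. By \eqref{eq:generic}, a bounded class of $L_0$ killed by $y_0$ lies in $\ker\alpha$, so it is not simple. Hence $y_0$ is positive on the chords and satisfies the first hypothesis of Lemma \ref{l:span}. Both properties hold in a neighborhood $O_0$ of $y_0$.

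For $\theta$ close to $\theta_0$, the chord $e$ is very short in $X(\mathcal D,x_\theta)$. Twist about $e$ so as to shorten $f$, until $f$ has length $O(x_\theta(e))$. The base lengths do not change, and the other chords stay long. By Lemmas \ref{l:steering} and \ref{l:reversal}, we then reach a fixed type $\tau$ as in Section \ref{s:unipotent}. By Lemma \ref{l:lift}, all these deformations can be followed in the leaf of $X$.

Let $\mathcal Y$ be the set of $y\in O_0$ such that the unmarked leaf of $X$ contains forms $e^{i\theta}X(\tau,x+iu)$ with $x(a)$, $x(b)$ and $|x_{|L_0}-y|$ arbitrarily small. We have just seen that $y_0\in\mathcal Y$. If $y\in\mathcal Y$, then $y+\xi^*\in\mathcal Y$ for all small $\xi\in W(y)\otimes\R$. Indeed, Proposition \ref{p:unipotent} and Lemma \ref{l:lift} allow us to translate the base lengths by $x(a)\Lambda^*$, and $x(a)$ is arbitrarily small.

Choose $y_1\in\mathcal Y$ with $W(y_1)$ of maximal rank, and put $y=y_1+\xi^*$ with $\xi\in W(y_1)\otimes\R$ small and generic. Then $W(y)$ contains $W(y_1)$ and has the same rank. Moreover $y(k)\neq0$ whenever $k\cdot W(y)\neq0$. So $W(y)=L_0$ by Lemma \ref{l:span}, and Proposition \ref{p:congruence} applies to $y$. Since $y\in\mathcal Y$, and a twist ensures $x(b)>x(a)$, the leaf meets a standard section.
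\end{proof}

\begin{proposition}\label{p:exceptional}
Every point of $\widetilde\cH$ has a neighborhood in which the period $p$ of a form lying over $Z$ satisfies one of the following conditions, for classes in a fixed finite subset of $L$:
\begin{enumerate}
\item $p(k)=0$ for some $k\notin\Pi$;
\item $2g$ classes that are independent modulo $\Pi$ have collinear periods;
\item $p(k_i)\in\R\,p(e_i)$ for $i=1,2$, where $e_i\notin\Pi$, $k_i\notin\Q e_i+\Q\ker\alpha$, and $p(e_1),p(e_2)$ are independent over $\R$.
\end{enumerate}
Each of these conditions defines a semi-algebraic subset of $V$ of codimension at least two.
\end{proposition}

\begin{proof}
After a rotation, the forms in a small neighborhood have no vertical saddle connection and share the same graph. We measure classes by their coordinates in its edges. Let $X$ be one of these forms, and suppose that (1)--(3) all fail for bounded classes. We show that $X\notin Z$.

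\textit{Merging the zeros.} Rotate slightly so that $\Re p$ has the same kernel as $p$, and add a small generic coboundary to the lengths. Move one vertex horizontally until the strip of an edge collapses. If two strips collapsed at once, their edges would have the same endpoints, and would form a bounded simple class of period zero. This is excluded by the failure of (1) and by non-resonance. So, after adjusting the imaginary part, we can contract a single edge. By repeating this we reach a form with one zero, whose chords have bounded classes.

\textit{Turning the direction.} Multiply this form by $e^{-i\theta}$ and increase $\theta$, until some chords become vertical. Suppose that there are $j$ of them and that they all lie in $\Pi$. Then all the vertical saddle connections are simple classes in $\Pi$, so they are bounded. The strips of the other chords still have positive width, and they persist when $\theta$ increases a little more, to a direction without saddle connections. They give chords that differ from the old ones by vertical saddle connections on their sides, hence by bounded classes.

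The $j$ collapsed chords now have small real part, so they are, up to sign, sums of the $j$ remaining new chords. These two families therefore span the same space. So the remaining new chords are parallel to the collapsed ones, lie in $\Pi$, and are bounded. In particular the new diagram describes all the directions immediately after the collapse, and we can go on turning.

At each such collapse some $\alpha(\pi_E)$ is vertical. So, after a bounded number of them, we reach the first angle $\theta_1>0$ at which a saddle connection not in $\Pi$ is vertical. At this angle some bounded chord $e_1\notin\Pi$ collapses. Decreasing $\theta$ gives in the same way $\theta_2<0$ and $e_2$. We have $\theta_1-\theta_2\leq\pi$. In case of equality, all the chords not in $\Pi$ would be parallel, which is (2). So $p(e_1),p(e_2)$ are independent. As (3) fails, \eqref{eq:generic} holds at $\theta_1$ or at $\theta_2$, and Lemma \ref{l:degeneration} applies.

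\textit{Codimension.} The assertion is clear for (1) and (2). At a point satisfying (3), take real coordinates on $\C$ in which $p=(u,v)$, with $v(e_1)=0$ and $u(e_2)=0$. The differential of $\det(p(e_1),p(k_1))$ is $\dot v(\kappa)$, where $\kappa=u(e_1)k_1-u(k_1)e_1$. As $p(\kappa)=0$ and $k_1\notin\Q e_1+\Q\ker\alpha$, we have $\kappa\notin\Pi\otimes\R$. So this differential is non-zero. The differential of the second equation is likewise non-zero and involves only $\dot u$. So they are independent. If $n=1$, they are also independent of the differential of the volume, unless $u$ lies in the plane dual to $\langle e_1,k_1\rangle$. That condition has codimension $2g-2\geq4$ in $\Hom(L,\C)$.
\end{proof}

\section{Dynamics of the modular group}\label{s:dynamics}

The group $\Gamma$ is a lattice in $G=\Sp(2g,\R)\ltimes\Hom(\R^{2g},\Pi\otimes\R)$, and $G$ acts transitively on $V$. Indeed, modulo the translations, a period is an element of $H^1(\Sigma,\C/\alpha(\Pi\otimes\R))$. It amounts to at most two independent vectors of $H^1(\Sigma,\R)$, with prescribed intersection. The stabilizer $Q$ of a period is an extension, by a vector group, of the stabilizer of these vectors in $\Sp(2g,\R)$. So $Q$ is generated by unipotents, and its normal closure is $G$. We use two theorems.
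\begin{itemize}
\item By the Mautner phenomenon \cite{Moore}, $Q$ acts ergodically on $\Gamma(N)\backslash G$. Equivalently, $\Gamma(N)$ acts ergodically on $V$.
\item By Ratner's theorem \cite{Ratner}, $\overline{\Gamma(N)Q}=\Gamma(N)H$ for a closed connected subgroup $H\supset Q$.
\end{itemize}
The sets $\Gamma(N)\gamma H$, for $\gamma\in\Gamma$, are finitely many closed analytic submanifolds, any two of which are equal or disjoint. Hence $\overline{\Gamma p}$ is a real analytic submanifold of $V$, and each $\overline{\Gamma(N)\gamma p}$ is open and closed in it. As $V$ is connected, the set $V^\circ$ of periods with dense orbit is the same for $\Gamma$ and for each $\Gamma(N)$. It has full measure.

For a standard section $\sigma$ with $V_\sigma\neq\emptyset$, and the corresponding $N$, let $\Omega_\sigma$ be the union of the leaves of the forms $\gamma\sigma(p)$, with $\gamma\in\Gamma(N)$ and $p\in V_\sigma$. It is open in $\Per^{-1}(V)$.

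\begin{lemma}\label{l:sheet}
The set $\Omega_\sigma$ is connected, and contains at most one leaf of each period.
\end{lemma}

\begin{proof}
Let $\gamma\in\Gamma(N)$, with $p$ and $p\circ\gamma$ in $V_\sigma$. A small change of $\theta$ affects neither $\sigma(p)$ nor $\sigma(p\circ\gamma)$, and keeps both real parts in $U$. As $p(L)$ has rank at least two, we can thus assume that $\Re(e^{-i\theta}p)$ is dense. Proposition \ref{p:congruence} and Lemma \ref{l:lift} give
\begin{equation}\label{eq:univalent}
\sigma(p)\sim\gamma\,\sigma(p\circ\gamma).
\end{equation}
This is the second assertion.

The map $p\mapsto\Re(e^{-i\theta}p)$ fibers $V_\sigma$ over a slice $U'$ of the convex set $U$, with connected fibers. So $V_\sigma$ is connected. By Lemma \ref{l:dense}, the $\Gamma(N)$-translates of $U'$ cover the whole slice, except for a subset of a countable union of lines. Their union is therefore connected. It follows that $\Gamma(N)$ is generated by the elements $\gamma$ with $U'\cap\gamma U'\neq\emptyset$. For these elements, \eqref{eq:univalent} gives a leaf meeting both $\sigma(V_\sigma)$ and $\gamma\sigma(V_\sigma)$.
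\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\widetilde Z\subset\widetilde\cH$ be the preimage of $Z$. Proposition \ref{p:exceptional} gives the assertion on the size of $Z$. In particular $\widetilde\cH\setminus\widetilde Z$ is connected, and has full measure. It is the union of the sets $\Omega_\sigma$ contained in $\widetilde\cH$.

If two of them meet, the image of their intersection by $\Per$ is open and invariant under a congruence subgroup. So it contains $V^\circ$. By Lemma \ref{l:sheet}, the two sets contain the same unique leaf of period $p$, for every $p\in V^\circ$. By connectedness, this leaf is common to all our sets $\Omega_\sigma$. It is thus the only leaf of period $p$ in $\widetilde\cH\setminus\widetilde Z$. Its translates by $\Gamma(N)$ form the set $\Omega_\sigma\cap\Per^{-1}(\Gamma(N)p)$, which is dense in $\Omega_\sigma$. This proves (1).

Now let $\mathcal L$ be any leaf of $\cH$, with period $p$. By Lemma \ref{l:sheet}, its preimage in $\Omega_\sigma$ is $\Omega_\sigma\cap\Per^{-1}(S)$, for a $\Gamma(N)$-invariant subset $S$ of $\Gamma p$. As $\Per$ is open, the closure of this preimage in $\Omega_\sigma$ is $\Omega_\sigma\cap\Per^{-1}(\overline S)$. The set $S$ is a finite union of $\Gamma(N)$-orbits, so $\overline S$ is open and closed in $\overline{\Gamma p}$. This proves (2).
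\end{proof}

\begin{proof}[Proof of Theorem \ref{t:connected}]
The hypothesis on collinear periods holds outside countably many proper algebraic subsets of $V$. It excludes the three conditions of Proposition \ref{p:exceptional}. So the fiber avoids $\widetilde Z$, and Theorem \ref{t:main}(1) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:ergodic}]
Fix $\Omega_\sigma\subset\widetilde\cH$. It is invariant under $\Gamma(N)$, hence so is $\widetilde\cH$. It contains every point of $\widetilde\cH\setminus\widetilde Z$ with period in $V^\circ$, so it has full measure. By Lemma \ref{l:sheet}, a measurable saturated subset of $\cH$ lifts in $\Omega_\sigma$ to the preimage of a measurable $\Gamma(N)$-invariant subset of $V$. The latter has zero or full measure.
\end{proof}

\end{document}
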